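\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\frr}{\mathfrak{r}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\LJ}{\mathbf{LJ}}
\newcommand{\g}{\mathbf{G}}
\newcommand{\supp}{\mathbf{Supp}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\bc}{\backslash}
\newcommand{\lra}{\leftrightarrow}
\def\pr{\noindent\underline{\sl Proof}. }

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
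\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Global Jacquet-Langlands in positive characteristic]
{Global Jacquet-Langlands correspondence for all inner forms of $\GL(n)$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The global Jacquet-Langlands correspondence is known for all inner forms of the general linear group over a number field (Badulescu, Badulescu-Renard), and for multiplicative groups of division algebras over a function field (Badulescu-Roche). We prove it for all inner forms over a function field, with no condition on the characteristic, the algebra or the representations. It therefore holds over every global field. We also obtain the multiplicity one and strong multiplicity one theorems, and the classification of the cuspidal and residual spectra. The proof uses neither the invariant trace formula nor the fine spectral expansion.
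\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $D$ be a central division algebra of dimension $d^2$ over a global field $F$. When $F$ is a number field, Badulescu and Renard (\cite{BRe}, Theorem 1.4), completing \cite{Ba1}, describe the discrete automorphic spectrum of $\GL(n,D)$ in terms of that of $\GL(nd,F)$. The only hypothesis left in their theorem is that $F$ has characteristic zero. It comes from the comparison of invariant trace formulas in \cite{AC}. In positive characteristic, Badulescu and Roche \cite{BRo} prove the correspondence for $n=1$, and point to the non-invariance of the available trace formula as the reason for this restriction. To our knowledge the general case has remained open. It is the object of this paper.

\subsection{Some notation}
From now on $F$ is a global field of positive characteristic, with field of constants $\mathbb F_q$ and ring of adeles $\bbA$. Let $G_m$ and $G'_n$ be the algebraic groups over $F$ with rational points $\GL(m,F)$ and $\GL(n,D)$. When $n$ is fixed we set $N=nd$, $G=G_N$ and $G'=G'_n$. On all these groups, $RN$ is the reduced norm, $\nu=|RN|$, and $\times$ denotes normalized parabolic induction.

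Let $V$ be the finite set of places where $D$ is not split. For $v\notin V$ we identify $G_v=G(F_v)$ and $G'_v=G'(F_v)$. An element is {\it regular semisimple} if its reduced characteristic polynomial is separable. For $g\in G_v$ and $g'\in G'_v$, the notation $g\lra g'$ means that both are regular semisimple, with the same polynomial.

An irreducible unitary representation $u$ of $G_v$ is {\it compatible} if its character $\Theta_u$ is non-zero at some $g$ with $g\lra g'$. By \cite{BHLS} (see also \cite{BRo}, Theorem 2.5), there are then a unique irreducible unitary representation $|\LJ_v|(u)$ of $G'_v$ and a sign $\varepsilon(u)$ such that
\begin{equation}\label{LJ}
\Theta_u(g)=\varepsilon(u)\,\Theta_{|\LJ_v|(u)}(g')\qquad\text{for all } g\lra g'.
\end{equation}
For $v\notin V$ the map $|\LJ_v|$ is the identity.

A {\it discrete series} of $G'_n(\bbA)$ is an irreducible representation which occurs in the space of automorphic forms with a unitary central character that are square integrable modulo the center. Its multiplicity there is denoted by $\mult(\pi')$. Let $DS'_n$ be the set of classes of discrete series, and $DS_m$ the same set for $G_m$. Cuspidal representations are understood to be unitary. Their twists by real powers of $\nu$ are called {\it essentially cuspidal}. We say that $\pi\in DS_m$ is {\it $D$-compatible} if $d\,|\,m$ and $\pi_v$ is compatible for all $v\in V$.

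\subsection{Global results}

\begin{thm}\label{main}
Let $n\geq 1$.

{\rm (a)} There is a unique map $\g:DS'_n\to DS_{nd}$ such that $\g(\pi')_v=\pi'_v$ for all $\pi'$ and all $v\notin V$. It is a bijection from $DS'_n$ onto the set of $D$-compatible elements of $DS_{nd}$, and $|\LJ_v|(\g(\pi')_v)=\pi'_v$ for all $v\in V$.

{\rm (b)} We have $\mult(\pi')=1$ for all $\pi'\in DS'_n$.

{\rm (c)} An element of $DS'_n$ is determined by its local components at almost all places.
\end{thm}

By \cite{MW1} and \cite{Sha}, the discrete spectrum of the groups $G_m$ has multiplicity one, and it is parametrized by the pairs $(\rho,k)$ with $\rho$ cuspidal and $k\geq1$. The discrete series $MW(\rho,k)$ attached to such a pair is the Langlands quotient of
$\nu^{\frac{k-1}{2}}\rho\times\nu^{\frac{k-3}{2}}\rho\times\dots\times\nu^{-\frac{k-1}{2}}\rho$. For the inner forms we get the following.

\begin{thm}\label{classif}
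{\rm (a)} For each cuspidal $\rho\in DS_m$ there is a divisor $s_\rho$ of $d$ such that $MW(\rho,k)$ is $D$-compatible exactly when $s_\rho\,|\,k$.

{\rm (b)} The map $\rho\mapsto\rho'=\g^{-1}(MW(\rho,s_\rho))$ is a bijection from the set of cuspidal representations of all the $G_m(\bbA)$ onto the set of cuspidal representations of all the $G'_n(\bbA)$.

{\rm (c)} Set $\nu_{\rho'}=\nu^{s_\rho}$. For $k\geq1$, exactly one irreducible subquotient of
$$\nu_{\rho'}^{\frac{k-1}{2}}\rho'\times\nu_{\rho'}^{\frac{k-3}{2}}\rho'\times\dots\times\nu_{\rho'}^{-\frac{k-1}{2}}\rho'$$
is a discrete series, namely $\g^{-1}(MW(\rho,ks_\rho))$. Every discrete series of a group $G'_n(\bbA)$ arises in this way from a unique pair $(\rho',k)$.

{\rm (d)} Let $\alpha_1,\dots,\alpha_r$ and $\beta_1,\dots,\beta_l$ be essentially cuspidal representations of groups $G'_n(\bbA)$. If $\alpha_1\times\dots\times\alpha_r$ and $\beta_1\times\dots\times\beta_l$ have the same spherical subquotient at almost all places, then the two lists agree up to order.
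\end{thm}

With \cite{BRe} (Theorem 1.4, Propositions 1.5 and 1.6), both theorems now hold for every inner form of a general linear group over every global field. In positive characteristic they can be combined with the Ramanujan conjecture proved by L.~Lafforgue.

\begin{cor}\label{raman}
A discrete series of $G'_n(\bbA)$ which is tempered at one place $v\notin V$ is cuspidal, and tempered at all places.
\end{cor}

\subsection{Outline of the proof}
There are three steps.

--- We integrate the automorphic kernel over a compact set $X_t$ defined by Harder-Narasimhan polygons (Section \ref{TRUNC}). For suitable test functions at a finite set of places $S\supset V$, the integrals for $G$ and $G'$ are {\it equal} as soon as $t$ exceeds the size of the supports (Section \ref{GEOM}).

--- At a fixed level, the number of points of $X_t$ is bounded by a polynomial in $t$. The powers of a well chosen Hecke operator converge exponentially fast to the projection on a given isolated eigenspace. These two facts give a character identity for each eigenvalue outside the continuous spectrum, with no computation on the continuous spectrum (Section \ref{SPEC}).

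--- It remains to show that no discrete series $\pi'$ of $G'(\bbA)$ has its eigenvalue inside the continuous spectrum. For this we go up to a larger group $G'_{n+m}$. We show that an Eisenstein series built from $\pi'$ has a pole, and we study the exponents of its leading coefficient (Sections \ref{WORDS} and \ref{SUPP}).

\subsection{Comments on earlier work}
Functions with regular support are a classical tool of the simple trace formula, and they are the ones used in \cite{BRo}. The idea of comparing non-invariant trace formulas by matching weighted orbital integrals is due to Labesse \cite{Lab}. It was developed by Chaudouard and, for inner forms of $\GL(n)$ over number fields, by Lu \cite{Lu}. The truncation by polygons is that of L.~Lafforgue \cite{Laf1}, and Lemma \ref{stable} is a variant of the usual uniqueness argument for the Harder-Narasimhan filtration. Hecke operators or multipliers are used to remove the continuous spectrum in \cite{LV} and \cite{BLZZ}, among other places. The relation between poles of Eisenstein series and Arthur parameters is familiar for classical groups (see for instance \cite{JLZ}), and Lemma \ref{prefix} is modelled on the proof of the Langlands classification. The form of our statements is taken from \cite{Ba1}, Grbac's appendix to it, and \cite{BRe}.

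\section{Notation and known results}\label{NOT}

Whatever is said about $G'$ applies to $G$, by taking $D=F$.

\subsection{Degrees and lattices}
Define $\deg:\bbA^\times\to\bbZ$ by $|a|=q^{\deg a}$, and let $\deg v$ be the degree over $\mathbb F_q$ of the residue field at $v$. By a theorem of F.~K.~Schmidt, $\deg$ is onto. A finite set of places $S$ will be called {\it large} if it contains $V$ and the integers $\deg v$, $v\in S$, have greatest common divisor $1$. Every finite set is contained in a large one.

Fix a sheaf $\caO$ of maximal orders of $D$ on the smooth projective curve of $F$, with completions $\caO_v\subset D\otimes F_v$. Let $E=D^n$, a right $D$-vector space on which $G'(F)$ acts on the left. Set $L_v=\caO_v^n$, $K_v=\GL(n,\caO_v)$ and $K=\prod_vK_v$. For $v\notin V$ we identify $\caO_v$ with $M_d(O_v)$, where $O_v$ is the ring of integers of $F_v$. Then $K_v=\GL(N,O_v)$. Haar measures give volume $1$ to the $K_v$.

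For $S\supset V$, let $\caH^S$ be the spherical Hecke algebra of $G(\bbA^S)=G'(\bbA^S)$. A representation which is irreducible, or induced from an irreducible one, and which is unramified outside $S$ defines a character of $\caH^S$. We call it the {\it Hecke character} of the representation.

\subsection{Local results}
Besides (\ref{LJ}), we use two facts.

\medskip
(L1) The character of an irreducible smooth representation of $G'_v$ is locally constant on the regular semisimple set \cite{HC}. The restrictions to this set of the characters of inequivalent irreducible representations are linearly independent. This follows from the local integrability of characters (\cite{Le1}, \cite{Ba2}, \cite{Le2}). The same then holds for $G'_S=\prod_{v\in S}G'_v$.

\medskip
(L2) For every cuspidal $\rho\in DS_m$, the representation $MW(\rho,d)$ is $D$-compatible. Indeed, its local components are the representations $u(\rho_v,d)$ with $\rho_v$ unitary generic, and $u(\rho_v,k)$ is compatible whenever the index of $D\otimes F_v$ divides $k$ (\cite{BRe}, Proposition 15.4, stated there in any characteristic; see also \cite{BHLS}).

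\subsection{Multisets of cuspidal representations}\label{multi}
We consider finite multisets of essentially cuspidal representations of the groups $G_m(\bbA)$, and write their union additively. Such a representation is uniquely of the form $\nu^x\rho$, with $x\in\bbR$ and $\rho\in DS_m$ cuspidal. We call $x$ its {\it exponent}, $m=\deg\rho$ its {\it degree}, and $xm$ its {\it weight}. The degree and the weight $\wt$ are extended additively to multisets. The Satake parameters and the Hecke character of a multiset are those of the representation induced from its elements. Set
$$[\rho,k]=(\nu^{\frac{k-1}{2}}\rho,\nu^{\frac{k-3}{2}}\rho,\dots,\nu^{-\frac{k-1}{2}}\rho).$$
This multiset has the same Satake parameters as $MW(\rho,k)$. We call it a {\it segment}, and we call a sum of segments a {\it centered} multiset. A centered multiset has weight $0$. Two segments $[\rho,k]$ and $[\rho,l]$ with $k\equiv l \bmod 2$ have a common element. Hence:

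\begin{lemme}\label{one}
If a translate by a real power of $\nu$ of $[\rho_1,k_1]+\dots+[\rho_r,k_r]$, $r\geq1$, is contained in $[\rho,k]$, then $r=1$ and $\rho_1=\rho$.
\end{lemme}

\subsection{Global results used in the proof}
\

(G1) Two multisets with the same Satake parameters at almost all places are equal (\cite{JS}, II, Theorem 4.4).

\medskip
(G2) Let $\rho_1,\rho_2$ be cuspidal representations of groups $G_m(\bbA)$, unramified outside $S$. The rational function $L^S(z,\rho_1\times\rho_2^\vee)$ of $q^{-z}$ has neither zero nor pole for $\Re z>1$. It does not vanish at $z=1$, and it has a pole there if $\rho_1=\rho_2$ (\cite{JS}; \cite{Laf2}, Appendice B and Th\'eor\`eme VI.10).

\medskip
(G3) Only finitely many cuspidal representations of $G'_n(\bbA)$ have prescribed local components outside a given finite set of places \cite{BB}.

\medskip
Let $S\supset V$ be finite. By weak approximation there is an idele $a$ of degree $1$ with $a_v=1$ for all $v\in S$. We view $\Xi=a^\bbZ$ as a central subgroup and set
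$$X=G(F)\Xi\bc G(\bbA),\qquad X'=G'(F)\Xi\bc G'(\bbA).$$
Let $R$ and $R'$ be the regular representations on $L^2(X)$ and $L^2(X')$. The discrete part of $R'$ is the sum of the discrete series $\pi'$ trivial on $\Xi$, with multiplicities $\mult(\pi')$. A {\it level} is a group $J=J_S\times\prod_{v\notin S}K_v$ with $J_S$ open in $\prod_{v\in S}K_v$.

\medskip
(G4) The discrete part of $L^2(X')^J$ has finite dimension. Its orthogonal complement embeds, isometrically and $\caH^S$-equivariantly, in a finite sum of direct integrals of spaces
$$(\nu^{i\theta_1}\sigma_1\times\dots\times\nu^{i\theta_r}\sigma_r)^J .$$
In each integral $r\geq2$, the $\sigma_j$ are fixed discrete series unramified outside $S$, and $(\theta_j)$ runs over a compact subset of $(\bbR/\frac{2\pi}{\log q}\bbZ)^r$. This is the spectral decomposition of Langlands and Morris (\cite{MW2}, VI.2), together with the finiteness theorem \cite{LL}, Th\'eor\`eme 7.1.1.

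\medskip
The general facts on constant terms that we need are recalled in Section \ref{WORDS}.

\section{Truncation}\label{TRUNC}

\subsection{Degrees of subspaces}
For $x\in G'(\bbA)$, the lattices $x_vL_v$ define a vector bundle $\caE_x$ on the curve, with generic fiber $E$. A $D$-subspace $W$ of $E$ defines a saturated subbundle $\caE_x(W)$. Set $\rk\, W=d\dim_DW$ and
$$\delta_x(W)=\frac1d\big(\deg\caE_x(W)-\dim_DW\cdot\deg\caO\big),\qquad
\delta^0_x(W)=\delta_x(W)-\frac{\rk\, W}{N}\,\delta_x(E).$$
These numbers depend only on $xK$, and for fixed $x$ they are bounded above. We have $\delta_{\gamma x}(\gamma W)=\delta_x(W)$ for $\gamma\in G'(F)$. If $y\in G'(\bbA)$ stabilizes $W\otimes\bbA$, its determinant on this $\bbA$-module is $RN(y|_W)^d$, so
\begin{equation}\label{shift}
\delta_{yx}(W)=\delta_x(W)+\deg RN(y|_W).
\end{equation}
By the Iwasawa decomposition, $\delta_x(W)$ is therefore an integer. Also $\delta^0_x$ is unchanged when $x$ is multiplied by a central element. The sequence
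$$0\to\caE_x(W\cap W')\to\caE_x(W)\oplus\caE_x(W')\to\caE_x(W+W')$$
is exact and its last map has torsion cokernel. Hence
\begin{equation}\label{super}
\delta^0_x(W\cap W')+\delta^0_x(W+W')\geq\delta^0_x(W)+\delta^0_x(W').
\end{equation}

For $g\in G'(\bbA)$ set $\ell(g)=\sup_{x,W}|\delta^0_{xg}(W)-\delta^0_x(W)|$. If $b$ is an idele such that $b_vL_v\subset g_vL_v\subset b_v^{-1}L_v$ for all $v$, then $\ell(g)\leq 2N|\deg b|$. So $\ell$ is bounded on compact sets. It is invariant under the center, and $\ell(g_1g_2)\leq\ell(g_1)+\ell(g_2)$. For a compactly supported function $f$, let $\ell(f)$ be the supremum of $\ell$ on the support of $f$.

\subsection{The sets $X'_t$}
For $t>0$ set
$$\kappa_{x,t}(W)=\delta_x^0(W)-t\cdot\rk\, W\cdot(N-\rk\, W).$$
Let $X'_t$ be the set of $x\in X'$ such that $\kappa_{x,t}(W)\leq0$ for all $W$. These sets are right $K$-invariant, they increase with $t$, and their union is $X'$. For $G$ they are denoted by $X_t$.

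\begin{lemme}\label{count}
For every level $J$, the set $X'_t/J$ is finite, of cardinality $O((1+t)^{N})$.
\end{lemme}

\pr Let $b$ be an idele of positive degree which is trivial at all places but one. For $\mu\in\bbZ^n$ set $b^\mu=\mathrm{diag}(b^{\mu_1},\dots,b^{\mu_n})$. By reduction theory (\cite{MW2}, I.2.1), there is a compact set $C\subset G'(\bbA)$ such that every point of $X'$ has a representative $b^\mu c$ with $c\in C$ and $\mu_1\geq\dots\geq\mu_n=0$. Here we use that, for $\omega$ a compact set of upper triangular matrices, the sets $b^{-\mu}\omega b^\mu$ stay in a fixed compact set.

Let $W$ be the first coordinate line. By (\ref{shift}),
$$\delta^0_{b^\mu}(W)=d\deg b\,\Big(\mu_1-\frac1n\sum_i\mu_i\Big)\geq\frac{\mu_1}{n}.$$
If $b^\mu c\in X'_t$, we get $\mu_1/n\leq tN^2+\sup_C\ell$. This leaves $O((1+t)^{n-1})$ values of $\mu$, and $C$ meets finitely many cosets of $J$.\qed

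\begin{lemme}\label{stable}
Let $\gamma\in G'(F)$ and $x\in G'(\bbA)$ satisfy $\ell(x^{-1}\gamma x)\leq t$. Then $x\in X'_t$ if and only if $\kappa_{x,t}(W)\leq0$ for all the $D$-subspaces $W$ which are stable under $\gamma$.
\end{lemme}

\pr The function $\kappa=\kappa_{x,t}$ is bounded above and takes its values in a finite union of cosets of $\bbZ$. So it attains its maximum at some $W$. It suffices to show that $W'=\gamma^{-1}W$ equals $W$. With $g=x^{-1}\gamma x$ we have $\delta^0_x(W')=\delta^0_{xg}(W)$, so $\kappa(W')\geq\kappa(W)-t$. The spaces $W\cap W'$ and $W+W'$ have ranks $\rk\, W-j$ and $\rk\, W+j$ for some integer $j\geq0$. By (\ref{super}),
$$2\kappa(W)\geq\kappa(W\cap W')+\kappa(W+W')\geq\kappa(W)+\kappa(W')+2tj^2\geq2\kappa(W)+t(2j^2-1).$$
Thus $j=0$.\qed

\section{Transfer of functions and comparison of truncated traces}\label{GEOM}

\subsection{Local test functions}\label{test}
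Let $v$ be a place, and fix a regular semisimple conjugacy class of $G'_v$. For $g'$ in this class, $F_v[g']$ is a product of fields. Let $e_1,\dots,e_k$ be its primitive idempotents. They lie in a common maximal order, and maximal orders are conjugate. So we may choose $g'$ in such a way that {\it the $e_j$ preserve $L_v$}.

Let $T=F_v[g']^\times$ be the centralizer of $g'$, with a Haar measure $dy$. Let $M\supset T$ be the centralizer of the $e_j$. It is a product of $k$ unit groups of central simple algebras over $F_v$. The valuations of their reduced norms give a surjective morphism
$$(\val_1,\dots,\val_k):M\to\bbZ^k.$$
Choose a finite subset $\caM_v$ of $M$ which maps bijectively onto $\{0,1,\dots,N!-1\}^k$.

Let $U_v$ be an open compact neighborhood of $g'$ in $T$, consisting of regular semisimple elements no two of which are conjugate. Every small enough open compact neighborhood has this property. The map $(x,y)\mapsto x^{-1}yx$ is an open embedding of $(T\bc G'_v)\times U_v$ in $G'_v$. We define $f'_v\in C_c^\infty(G'_v)$ to be zero outside its image, and by
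$$f'_v(x^{-1}yx)=\frac1{|\caM_v|}\sum_{m\in\caM_v}\int_T1_{mK_v}(y_1x)\,dy_1\qquad(y\in U_v)$$
on the image. This function has three properties.

\medskip
(T1) If $y\in U_v$ and $w$ is a function on $T\bc G'_v/K_v$, then
$$\int_{T\bc G'_v}f'_v(x^{-1}yx)\,w(x)\,dx=\frac1{|\caM_v|}\sum_{m\in\caM_v}w(m).$$

(T2) If $f'_v(g)\neq0$, the idempotents of $F_v[g]$ preserve $L_v$. Indeed $g$ is conjugate under $K_v$ to some $m^{-1}ym$ with $m\in M$ and $y\in U_v$, and the primitive idempotents of $F_v[m^{-1}ym]$ are the $e_j$.

\medskip
(T3) For every irreducible smooth representation $\sigma$ of $G'_v$,
$$\tr\sigma(f'_v)=\int_{U_v}|\Delta(y)|\,\Theta_\sigma(y)\,dy .$$
Here $\Delta(y)$ is the Weyl discriminant, which depends only on the characteristic polynomial of $y$. This follows from the Weyl integration formula and (T1) with $w=1$.

\medskip
Now choose $g\in G_v$ with $g\lra g'$ such that the idempotents of $F_v[g]$ preserve $O_v^N$. We identify $F_v[g]$ with $F_v[g']$ by $g\mapsto g'$. This preserves characteristic polynomials. The same construction on $G_v$, {\it with the same set $U_v$ and the same measure on $T$}, gives a function $f_v$. We call $(f_v,f'_v)$ a {\it test pair} at $(g,g')$.

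\subsection{The comparison}
For $f'\in C_c^\infty(G'(\bbA))$ set $\bar f'(g)=\sum_{\xi\in\Xi}f'(\xi g)$ and
$$I'_t(f')=\int_{X'_t}\ \sum_{\gamma\in G'(F)}\bar f'(x^{-1}\gamma x)\,dx .$$
This converges absolutely, since $X'_t$ is compact. If $f'$ is bi-invariant under a level $J$, then $I'_t(f')$ is the trace of the finite rank operator $1_{X'_t}R'(f')$ on $L^2(X')^J$. We define $I_t$ for $G$ in the same way.

\begin{prop}\label{geom}
Let $S$ be large, let $(f_v,f'_v)$ be a test pair for each $v\in S$, and let $h\in\caH^S$. Set $f=(\otimes_{v\in S}f_v)\otimes h$ and $f'=(\otimes_{v\in S}f'_v)\otimes h$. Then
$$I_t(f)=I'_t(f')\qquad\text{for all } t>\max(\ell(f),\ell(f')).$$
\end{prop}

\pr We compute $I'_t(f')$, and check that the result does not involve $D$.

\medskip
{\it Step 1: the conjugacy classes.} Suppose that $\gamma\in G'(F)$ contributes. Its characteristic polynomial $\Phi\in F[Y]$ has the following property:

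\begin{center}
$(*)$\quad for each $v\in S$, $\Phi$ is the characteristic polynomial of an element $y_v$ of $U_v$.
\end{center}

\noindent The element $y_v$ is unique, and $\Phi$ is separable with non-zero constant term.

Conversely, let $\Phi\in F[Y]$ satisfy $(*)$. Let $\Phi=\Phi_1\cdots\Phi_r$ be its factorization over $F$, and set $N_i=\deg\Phi_i$ and $F_i=F[Y]/(\Phi_i)$. For $v\in V$, the degree of each irreducible factor of $\Phi$ over $F_v$ is divisible by the index of $D\otimes F_v$. By the Brauer-Hasse-Noether theorem, $F_i$ splits $D$. Hence $d\,|\,N_i$, and $F_i$ embeds in $M_{N_i/d}(D)$ as a maximal subfield. So $\Phi$ is the characteristic polynomial of some $\gamma\in G'(F)$, and $\gamma$ is unique up to conjugacy by the Skolem-Noether theorem. Thus, for $G'$ as for $G$, the relevant classes are indexed by the polynomials satisfying $(*)$.

Fix such a $\Phi$ and such a $\gamma$. The centralizer of $\gamma$ is the torus $T_\Phi$ with rational points $\prod_iF_i^\times$. The contribution of the class of $\gamma$ is
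\begin{equation}\label{class}
\int_{T_\Phi(F)\Xi\bc G'(\bbA)}1_{X'_t}(x)\,\bar f'(x^{-1}\gamma x)\,dx .
\end{equation}
For $v\in S$ we give $T_\Phi(F_v)$ the measure transported by $Y\mapsto y_v$ from the torus of \ref{test}. For $v\notin S$ we give volume $1$ to its maximal compact subgroup. These measures are the same for $G$ and $G'$.

\medskip
{\it Step 2: the truncation.} Set $E_i=\ker\Phi_i(\gamma)$. It has dimension $d$ over $F_i$, so it is a simple module over $F_i\otimes D^{\mathrm{op}}$. The $\gamma$-stable $D$-subspaces of $E$ are therefore the $E_I=\bigoplus_{i\in I}E_i$, for $I\subset\{1,\dots,r\}$. Set $\Phi_I=\prod_{i\in I}\Phi_i$ and
$$u(x)=(\delta_x(E_1),\dots,\delta_x(E_r))\in\bbZ^r .$$
Comparing $\caE_x(E_I)$ with its subsheaf $\bigoplus_{i\in I}\caE_x(E_i)$, we find
$$\delta_x(E_I)=\sum_{i\in I}u_i(x)+\epsilon_I(x^{-1}\gamma x),$$
where
\begin{equation}\label{defect}
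\epsilon_I(g)=\sum_v\frac1d\log_q\Big[L_v\cap\ker\Phi_I(g_v):\bigoplus_{i\in I}L_v\cap\ker\Phi_i(g_v)\Big].
\end{equation}
On the support of $\bar f'$, the terms with $v\in S$ vanish by (T2). For $v\notin S$, the $M_N(O_v)$-module $L_v$ is a sum of $d$ copies of $O_v^N$, so the term at $v$ is the same for $G'$ and for $G$. Thus, on the support of the test functions, the family $\epsilon=(\epsilon_I)_I$ is a function of $g^S$ only, and it is the same function for both groups.

Given $\epsilon$, let $\Omega_t(\epsilon)$ be the set of $u\in\bbZ^r$ such that, for all $I$,
$$\sum_{i\in I}u_i+\epsilon_I-\frac{N_I}{N}\Big(\sum_{i=1}^ru_i+\epsilon_{\{1,\dots,r\}}\Big)\leq tN_I(N-N_I),
\qquad N_I=\sum_{i\in I}N_i .$$
This set is invariant under translation by $\mathbf N=(N_1,\dots,N_r)$. On it, the $r$ numbers $u_i-\frac{N_i}{N}\sum_ju_j$ are bounded above and have sum zero. Hence $\Omega_t(\epsilon)/\bbZ\mathbf N$ is finite. Let $c_t(\epsilon)$ be its cardinality. By Lemma \ref{stable}, the condition $x\in X'_t$ in (\ref{class}) may be replaced by $u(x)\in\Omega_t(\epsilon(x^{-1}\gamma x))$.

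\medskip
{\it Step 3: integration over the torus.} By (\ref{shift}), left translation by $y=(y_i)\in T_\Phi(\bbA)$ adds $(\deg N_{F_i/F}(y_i))_i$ to $u(x)$. Let $T_\Phi(\bbA)^1$ be the kernel and $\Lambda\subset\bbZ^r$ the image of this morphism. The generator $a$ of $\Xi$ is sent to $\mathbf N$. Taking the $y_i$ in $\bbA^\times$, we see that $\Lambda\supset N!\,\bbZ^r$. So (\ref{class}) equals
$$\vol\big(T_\Phi(F)\bc T_\Phi(\bbA)^1\big)\int_{T_\Phi(\bbA)\bc G'(\bbA)}\bar f'(x^{-1}\gamma x)\,w(x)\,dx,$$
where $w(x)$ is the cardinality of
$$\big((u(x)+\Lambda)\cap\Omega_t(\epsilon(x^{-1}\gamma x))\big)/\bbZ\mathbf N .$$
The function $w$ is left $T_\Phi(\bbA)$-invariant and right $K$-invariant.

\medskip
{\it Step 4: integration at the places of $S$.} For $v\in S$ write $\gamma=x_vy_vx_v^{-1}$. Fix $x^S\in G'(\bbA^S)$. By (T1), integrating over the places of $S$ amounts to taking the mean of $w$ over the points
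$$x(m)=((x_vm_v)_{v\in S},x^S),\qquad m=(m_v)\in\prod_{v\in S}\caM_v .$$
The family $\epsilon$ is the same at all these points.

The projector of $E$ onto $E_i$ equals $\sum_{j\in A_{v,i}}x_ve_jx_v^{-1}$, where $A_{v,1},\dots,A_{v,r}$ is a partition into non-empty subsets of the set indexing the idempotents at $v$. So $x_vm_vx_v^{-1}$ stabilizes each $E_i\otimes F_v$, and (\ref{shift}) gives
$$u_i(x(m))=u_i\big((x_v)_{v\in S},x^S\big)-\sum_{v\in S}\deg v\sum_{j\in A_{v,i}}\val_j(m_v).$$
The numbers $\val_j(m_v)$ run independently over all the classes modulo $N!$, and the integers $\deg v$ generate $\bbZ$. Therefore $u(x(m))$ is uniformly distributed in $(\bbZ/N!\,\bbZ)^r$, hence in $\bbZ^r/\Lambda$. The mean of $w$ is thus $c_t(\epsilon)/[\bbZ^r:\Lambda]$, and (\ref{class}) equals
$$\frac{\vol\big(T_\Phi(F)\bc T_\Phi(\bbA)^1\big)}{[\bbZ^r:\Lambda]}
\int_{T_\Phi(\bbA^S)\bc G(\bbA^S)}\bar h(x^{-1}\gamma x)\,c_t\big(\epsilon(x^{-1}\gamma x)\big)\,dx .$$
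Here $\bar h(g)=\sum_{\xi\in\Xi}h(\xi g)$, and $\epsilon$ is given by the terms $v\notin S$ of (\ref{defect}).

\medskip
The same formula holds for $G$, with an element of $G(F)$ of characteristic polynomial $\Phi$ in place of $\gamma$. The two elements are conjugate in $G_v$ for all $v\notin S$. They are conjugate under $K_v$ when both lie in $K_v$ and the discriminant of $\Phi$ is a unit at $v$. So they are conjugate in $G(\bbA^S)$, and the two contributions are equal.\qed

\section{Character identities}\label{SPEC}

In this section $n$ is fixed and $S$ is large. For a character $\chi$ of $\caH^S$, let $DS(\chi)\subset DS_N$ and $DS'(\chi)\subset DS'_n$ be the sets of discrete series which are unramified outside $S$ and have Hecke character $\chi$.

\begin{defi}
We say that $\chi$ is {\it isolated} if, neither for $G$ nor for $G'$, it is the Hecke character of a representation $\sigma_1\times\dots\times\sigma_r$, where $r\geq2$ and the $\sigma_i$ are discrete series unramified outside $S$.
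\end{defi}

The set $DS(\chi)$ has at most one element, by (G1).

\begin{prop}\label{ident}
Assume that $\chi$ is isolated and that $DS'(\chi)$ is finite. If $g\in G_S$ and $g'\in G'_S$ satisfy $g_v\lra g'_v$ for all $v\in S$, then
$$\sum_{\pi\in DS(\chi)}\Theta_{\pi_S}(g)=\sum_{\pi'\in DS'(\chi)}\mult(\pi')\,\Theta_{\pi'_S}(g').$$
\end{prop}

\pr We may assume that one of the two sets is non-empty. The central element $a$ lies in $G(\bbA^S)$, so it acts in all these representations by the same scalar of modulus one. After twisting by some $\nu^{i\theta}$, we may assume that they are trivial on $\Xi$.

Choose test pairs at the $(g_v,g'_v)$, after conjugating these elements if necessary. Let $f_S$ and $f'_S$ be their tensor products. Choose levels $J$ and $J'$ such that $f_S$ and $f'_S$ are bi-invariant under $J_S$ and $J'_S$.

Let $\Sigma$ be the set of Hecke characters of all the representations, discrete or induced, which appear in the description (G4) of $L^2(X)^J$ and of $L^2(X')^{J'}$. We give it the topology of pointwise convergence. It is the union of a finite set and of finitely many compact sets which do not contain $\chi$. So $\Sigma\setminus\{\chi\}$ is compact. The character $\chi$ and the elements of $\Sigma$ are real on the self-adjoint elements of $\caH^S$, and these span $\caH^S$. By compactness there are self-adjoint elements $h_1,\dots,h_k$ of $\ker\chi$ with no common zero on $\Sigma\setminus\{\chi\}$. For $\lambda>0$ small, $h=1-\lambda\sum_ih_i^2$ then satisfies
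$$\chi(h)=1,\qquad|\eta(h)|\leq\vartheta\quad\text{for all }\eta\in\Sigma\setminus\{\chi\},$$
with some $\vartheta<1$.

Let $P_\chi$ be the orthogonal projection of $L^2(X')^{J'}$ onto the $\chi$-eigenspace of the discrete part. It has finite rank, and $\|R'(h^j)-P_\chi\|\leq\vartheta^j$ for all $j\geq1$. The trace of an operator of rank at most $r$ is bounded by $r$ times its norm. So Lemma \ref{count} gives
$$I'_t(f'_S\otimes h^j)=\tr\big(1_{X'_t}R'(f'_S)P_\chi\big)+O\big((1+t)^N\vartheta^j\big),$$
uniformly in $t$ and $j$. The same holds for $G$.

Since $\ell$ is subadditive, there is $C>0$ such that $\ell(f_S\otimes h^j)$ and $\ell(f'_S\otimes h^j)$ are less than $Cj$ for all $j\geq1$. Take $t=Cj$ and let $j$ tend to infinity. The error term tends to $0$. The main term tends to $\tr(R'(f'_S)P_\chi)$, because $1_{X'_t}$ tends strongly to the identity. Proposition \ref{geom} now yields
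$$\sum_{\pi\in DS(\chi)}\tr\pi_S(f_S)=\sum_{\pi'\in DS'(\chi)}\mult(\pi')\,\tr\pi'_S(f'_S).$$
The two index sets are finite and do not depend on the test pairs. So we may take the $U_v$ so small that all the characters involved are constant on them. We conclude by (T3).\qed

\section{Cuspidal exponents}\label{WORDS}

\subsection{Words}
A {\it word} of size $n$ is a sequence $w=(\alpha_1,\dots,\alpha_r)$, where $\alpha_i$ is an essentially cuspidal representation of $G'_{n_i}(\bbA)$ and $\sum n_i=n$. The $\alpha_i$ are its {\it letters}. Write $\alpha_i=\nu^{e(\alpha_i)}\alpha_i^u$ with $\alpha_i^u$ cuspidal. The {\it weight} of $w$ is $\wt(w)=\sum_idn_i\,e(\alpha_i)$, and its {\it slope} is $\wt(w)/(nd)$. The {\it prefixes} of $w$ are the words $(\alpha_1,\dots,\alpha_j)$ with $1\leq j\leq r$. Such a prefix is {\it proper} if $j<r$.

Let $\psi$ be an automorphic form on $G'_n(\bbA)$, and let $P$ be the standard parabolic subgroup of type $(n_1,\dots,n_r)$. The cuspidal projection of the constant term $\psi_P$ is uniquely a finite sum $\sum_w\psi_w$ over words of this type. Here $\psi_w$ is a sum of products of a polynomial in the Harish-Chandra map $H_P$ and a function in the space induced (with the usual normalization) from the cusp forms of type $\alpha_1\otimes\dots\otimes\alpha_r$. The maps $\psi\mapsto\psi_w$ commute with right translations. See \cite{MW2}, I.3.2 to I.3.5.

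We call the $\psi_w$ the {\it cuspidal components} of $\psi$, and we say that $w$ is a {\it word of $\psi$} if $\psi_w\neq0$. The words of a space of automorphic forms are the words of its elements. When we speak of the words of a discrete series, a realization as an irreducible space of square integrable forms is understood. The following facts are standard.

\medskip
(W1) A non-zero automorphic form has at least one word (\cite{MW2}, I.3.7). The same is true on Levi subgroups.

\medskip
(W2) An automorphic form with a unitary central character is square integrable modulo the center if and only if all the proper prefixes of its words have negative weight (\cite{MW2}, I.4.11). The words themselves have weight $0$.

\medskip
(W3) If $(\alpha_1,\dots,\alpha_r)$ is a word of an irreducible space $\pi'$, then $\pi'$ embeds in $\alpha_1\times\dots\times\alpha_r$. This is seen by filtering by the degree of the polynomials in $H_P$.

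\begin{lemme}\label{prefix}
Let $\psi\neq0$ be an automorphic form on $G'_n(\bbA)$. Let $c$ be the largest slope of a prefix of a word of $\psi$, and let $b$ be the smallest size of such a prefix of slope $c$. There is a discrete series $\sigma'$ of $G'_b(\bbA)$ such that every word of $\nu^c\sigma'$ is a prefix of a word of $\psi$.
\end{lemme}

\pr Let $Q$ be the standard parabolic subgroup of type $(b,n-b)$, with $Q=G'_n$ if $b=n$, and let $\delta_Q$ be its modulus character. For $k\in K$, the function $m\mapsto\delta_Q^{-1/2}(m)\psi_Q(mk)$ is an automorphic form on $G'_b(\bbA)\times G'_{n-b}(\bbA)$. Write it as a finite sum $\sum_i\phi_{k,i}\otimes\phi'_{k,i}$, where both families are linearly independent.

By transitivity of constant terms, the concatenation of a word $w$ of size $b$ and a word $w'$ is a word of $\psi$ if and only if $\sum_i(\phi_{k,i})_w\otimes(\phi'_{k,i})_{w'}\neq0$ for some $k$. Applying (W1) to the non-trivial linear combinations of the $\phi'_{k,i}$, we see that the words of the forms $\phi_{k,i}$ are exactly the prefixes of size $b$ of the words of $\psi$.

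Choose $\phi_{k,i}$ having a word of slope $c$, and let $\omega$ be the product of the central characters of the letters of this word. The translates of $\phi_{k,i}$ by the center span a finite dimensional space in which $\omega$ occurs. So this space contains a form $\phi\neq0$ with central character $\omega$. The words of $\phi$ are among those of $\phi_{k,i}$, and they have slope $c$. By the choice of $b$ and $c$, their proper prefixes have slope $<c$. So $\nu^{-c}\phi$ is square integrable by (W2). The representation it generates is admissible and unitary, and we take for $\sigma'$ any irreducible subspace of it.\qed

\subsection{Eisenstein series}\label{eis}
Let $\tau\in DS'_m$ be cuspidal and let $\pi'\in DS'_n$. Let $P$ and $Q$ be the standard parabolic subgroups of $G'_{m+n}$ of types $(m,n)$ and $(n,m)$. For $\varphi\in\tau\times\pi'$ and $z\in\bbC$, let $\varphi_z\in\nu^z\tau\times\pi'$ be the section with the same restriction to $K$ as $\varphi$. For $\Re z$ large set
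$$\Eis(\varphi,z)(g)=\sum_{\gamma\in P(F)\bc G'_{m+n}(F)}\varphi_z(\gamma g),\qquad
M(z)\varphi_z(g)=\int_{U_Q(\bbA)}\varphi_z(\iota^{-1}ug)\,du .$$
Here $U_Q$ is the unipotent radical of $Q$, and $\iota$ is the permutation matrix which exchanges the two blocks. Both are rational functions of $q^{-z}$, with denominators independent of $g$, and their leading Laurent coefficients at any point are automorphic forms.

We refer to \cite{BL} for Eisenstein series induced from forms which need not be cuspidal, and for the ``geometric lemma'' which computes their cuspidal components and extends \cite{MW2}, II.1.7. Since $\tau$ is cuspidal, that formula takes the following form.

\medskip
(W4) The cuspidal components of $\Eis(\varphi,z)$ are given by a finite sum of terms, each rational in $q^{-z}$, of types
$$(\beta_1,\dots,\beta_i,\nu^z\tau,\beta_{i+1},\dots,\beta_r),\qquad0\leq i\leq r,$$
where $(\beta_1,\dots,\beta_r)$ is a word of $\pi'$. The terms with $i=0$ are the cuspidal components of $\varphi_z$. The others are their images under intertwining operators. Those with $i=r$ are the cuspidal components of $M(z)\varphi_z$.

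\medskip
Differentiation in $z$ only introduces polynomials in the Harish-Chandra map. So the Laurent coefficients at $z_0$ of such a term have the type obtained by setting $z=z_0$.

\section{The support of a discrete series}\label{SUPP}

\subsection{Existence of the support}

\begin{prop}\label{weak}
Let $S$ be large, let $n\geq1$, and let $\chi$ be a character of $\caH^S$.

{\rm (a)} The set $DS'(\chi)\subset DS'_n$ is finite.

{\rm (b)} If it is not empty, $\chi$ is the Hecke character of a centered multiset unramified outside $S$.
\end{prop}

\pr We use induction on $n$.

(a) By (W1) and (W3), each $\pi'\in DS'(\chi)$ embeds in some $\alpha_1\times\dots\times\alpha_r$, and the $\alpha_i$ are unramified outside $S$. By (G3), the case $r=1$ gives finitely many $\pi'$.

Suppose $r\geq2$. Assertion (b) for smaller groups attaches to each $\alpha_i$ a multiset with the same Hecke character. By (G1), the sum of these multisets depends only on $\chi$. So there are finitely many possibilities for the Hecke characters of the $\alpha_i$. These determine the $e(\alpha_i)$, so by (G3) there are finitely many possibilities for the $\alpha_i$. The component at $S$ of $\alpha_1\times\dots\times\alpha_r$ has finite length, and (a) follows.

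(b) Suppose that $\chi$ is not of this form. Then $DS(\chi)$ is empty. Moreover $\chi$ is isolated, by \cite{MW1} for $G$ and by the induction hypothesis for $G'$. By (a) and Proposition \ref{ident}, the sum of the $\mult(\pi')\Theta_{\pi'_S}$, $\pi'\in DS'(\chi)$, vanishes on the regular semisimple set. By (L1), $DS'(\chi)$ is empty.\qed

\medskip
Thus, for $\pi'\in DS'_n$, there is a centered multiset with the same Satake parameters as $\pi'$ at almost all places. It is unique by (G1). We call it the {\it support} of $\pi'$ and denote it by $\supp(\pi')$.

We set $\supp(\nu^x\pi')=\nu^x\supp(\pi')$, and we define the support of a word as the sum of the supports of its letters. A word and its support have the same weight. By (W3) and (G1), every word of a discrete series $\pi'$ has support $\supp(\pi')$.

\subsection{Discrete series supported on a segment}

\begin{prop}\label{segment}
Let $\pi=MW(\rho,k)\in DS_{nd}$. If $\pi$ is not $D$-compatible, no element of $DS'_n$ has support $[\rho,k]$. If $\pi$ is $D$-compatible, exactly one $\pi'\in DS'_n$ has this support. It satisfies $\mult(\pi')=1$, and $\pi'_v=|\LJ_v|(\pi_v)$ for all $v$.
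\end{prop}

\pr Let $S$ be a large set outside which $\pi$ is unramified, and let $\chi$ be the Hecke character of $\pi$. Then $DS(\chi)=\{\pi\}$. By Proposition \ref{weak}, $DS'(\chi)$ is finite, and it consists of the discrete series with support $[\rho,k]$ which are unramified outside $S$.

For $G$ as for $G'$, a product of $r\geq2$ discrete series has the Satake parameters of a sum of at least two segments. By (G1) and Lemma \ref{one}, $\chi$ is isolated. Proposition \ref{ident} gives
$$\sum_{\pi'\in DS'(\chi)}\mult(\pi')\,\Theta_{\pi'_S}(g')=\prod_{v\in S}\Theta_{\pi_v}(g_v).$$
The right hand side is zero if $\pi$ is not $D$-compatible. Otherwise, by (\ref{LJ}), it is up to a fixed sign the character at $g'$ of the irreducible representation $\otimes_{v\in S}|\LJ_v|(\pi_v)$. We conclude by (L1), since $S$ may be enlarged at will.\qed

\begin{cor}\label{tau}
For every cuspidal $\rho\in DS_m$, some group $G'_n(\bbA)$ has a cuspidal representation whose support is of the form $[\rho,s]$.
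\end{cor}

\pr By (L2) and the proposition, there is a discrete series with support $[\rho,d]$. Let $\nu^x\tau$, with $\tau$ cuspidal, be a letter of one of its words. Then $\nu^x\supp(\tau)$ is contained in $[\rho,d]$, and Lemma \ref{one} applies.\qed

\subsection{The support is always a segment}
Let $\pi'\in DS'_n$ be arbitrary. Write $\supp(\pi')$ as a sum of segments, and let $[\rho,k]$ be one of them {\it with $k$ maximal}. All the exponents in $\supp(\pi')$ lie between $-\frac{k-1}2$ and $\frac{k-1}2$. So does $e(\beta)$ for each letter $\beta$ of a word of $\pi'$, since it is a weighted mean of some of these exponents.

Let $\tau\in DS'_m$ be any cuspidal representation with support of the form $[\rho,s]$. It exists by Corollary \ref{tau}. Set
$$z_0=\frac{k+s}{2},\qquad\alpha=\nu^{z_0}\tau,$$
so that
\begin{equation}\label{suppalpha}
\supp(\alpha)=(\nu^{\frac{k-1}2+1}\rho,\dots,\nu^{\frac{k-1}2+s}\rho).
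\end{equation}

\begin{lemme}\label{pole}
There is an automorphic form $\psi\neq0$ on $G'_{m+n}(\bbA)$ all of whose words have the form
$$(\beta_1,\dots,\beta_i,\alpha,\beta_{i+1},\dots,\beta_r),\qquad 1\leq i\leq r,$$
where $(\beta_1,\dots,\beta_r)$ is a word of $\pi'$.
\end{lemme}

\pr We use the notation of \ref{eis}. Let $S$ be a large set outside which $\tau$ and $\pi'$ are unramified. Choose $\varphi=\otimes\varphi_v\neq0$ as follows. For $v\notin S$, $\varphi_v$ is spherical. For $v\in S$, $\varphi_v$ is right invariant under $U_Q(F_v)\cap K_v$ and supported in the open set $P(F_v)\iota^{-1}(U_Q(F_v)\cap K_v)$.

For $v\in S$, the value at $1$ of the local intertwining integral is a non-zero vector which does not depend on $z$. By the Gindikin-Karpelevich formula, the value at $1$ of $M(z)\varphi_z$, seen as a vector of $\pi'\otimes\tau$, is a fixed non-zero vector multiplied by
$$\frac{L^S(z)}{L^S(z+1)},\qquad\text{where}\quad
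L^S(z)=\prod_{\nu^x\rho\in\supp(\tau)}\ \prod_{\nu^y\rho_1\in\supp(\pi')}L^S(z+x-y,\rho\times\rho_1^\vee).$$
All the numbers $z_0+x-y$ are at least $1$. The value $1$ is reached for $x=-\frac{s-1}2$, $y=\frac{k-1}2$ and $\rho_1=\rho$. By (G2), the numerator has a pole at $z_0$ and the denominator is finite there. So $M(z)\varphi_z$ has a pole at $z_0$.

By (W1) applied to its leading coefficient, one of the terms with $i=r$ in (W4) has a pole at $z_0$. We have $e(\alpha)=z_0>\frac{k-1}{2}$, so $\alpha$ is not a letter of a word of $\pi'$. Hence the types listed in (W4) are still distinct at $z=z_0$, and this pole cannot be cancelled. So $\Eis(\varphi,z)$ has a pole at $z_0$.

Let $\psi$ be its leading Laurent coefficient. The terms with $i=0$ are entire in $z$, so they do not contribute to $\psi$.\qed

\begin{prop}\label{key}
We have $\supp(\pi')=[\rho,k]$. Moreover there are $c\in\bbR$ and a discrete series $\sigma'$ of $G'_{m+n}(\bbA)$ with support $[\rho,k+s]$ such that all the words of $\nu^c\sigma'$ have the form given in Lemma \ref{pole}.
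\end{prop}

\pr Apply Lemma \ref{prefix} to the form $\psi$ of Lemma \ref{pole}. We get a number $c$ and a discrete series $\sigma'$. The words of $\psi$ have weight $\wt(\alpha)>0$, so $c>0$.

Let $w$ be a word of $\nu^c\sigma'$. It is a prefix of a word of $\psi$, and it has positive weight. By (W2) it is not a prefix of a word of $\pi'$, so $\alpha$ is one of its letters. But $\alpha$ is never the first letter. Removing it from $w$ therefore leaves a {\it non-empty} prefix $w_0$ of a word of $\pi'$, and
\begin{equation}\label{sum}
\supp(w_0)+\supp(\alpha)=\nu^c\supp(\sigma').
\end{equation}

The multiset $\supp(\sigma')$ is centered, by Proposition \ref{weak}. By (\ref{suppalpha}), the only element of largest exponent on the left of (\ref{sum}) is $\nu^{\frac{k-1}2+s}\rho$. So we can write $\supp(\sigma')=[\rho,l]+\frr$, where $\frr$ is a sum, possibly empty, of segments of length at most $l$, and where
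\begin{equation}\label{top}
c+\frac{l-1}2=\frac{k-1}2+s .
\end{equation}
The smallest exponent on the right of (\ref{sum}) is $c-\frac{l-1}2$. On the left, all the exponents are at least $-\frac{k-1}2$, and one of them is $\frac{k+1}2$. Thus
$$-\frac{k-1}2\leq c-\frac{l-1}2\leq\frac{k+1}2 .$$
Combining these inequalities with (\ref{top}), we get
$$c\geq\frac s2\qquad\text{and}\qquad l\geq s .$$
Equation (\ref{top}) also says that $z_0=c+\frac{l-s}2$. Taking weights in (\ref{sum}), we find
$$\wt(w_0)=c\,(\deg\frr+l\deg\rho)-z_0\,s\deg\rho=c\deg\frr+(l-s)\Big(c-\frac s2\Big)\deg\rho .$$
Both terms on the right are non-negative. On the other hand, (W2) shows that $\wt(w_0)\leq0$, with equality only if $w_0$ is a whole word of $\pi'$. So $w_0$ is a word of $\pi'$, and $\frr$ is empty.

Now (\ref{sum}) reads $\supp(\pi')+\supp(\alpha)=\nu^c[\rho,l]$. By Lemma \ref{one}, $\supp(\pi')=[\rho,k]$. It follows that $l=k+s$ and that $\sigma'$ is a representation of $G'_{m+n}(\bbA)$. The words of $\nu^c\sigma'$ are then whole words of $\psi$.\qed

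\section{Global results}

\subsection{The correspondence and the multiplicity one theorems}
We prove Theorem \ref{main}. Let $\pi'\in DS'_n$. By Proposition \ref{key}, its support is a segment $[\rho,k]$, and we set $\g(\pi')=MW(\rho,k)$. Proposition \ref{segment} shows that $\g$ is a bijection onto the set of $D$-compatible discrete series, that it has the stated local properties, and that $\mult(\pi')=1$. The uniqueness of $\g$ follows from (G1). Two discrete series which agree at almost all places have the same support, hence the same image under $\g$, so they are equal.\qed

\subsection{Cuspidal and residual representations}
We prove Theorem \ref{classif}. Fix a cuspidal representation $\rho$ of some $G_j(\bbA)$.

We first show that the cuspidal representation of Corollary \ref{tau} is unique. Let $\tau_1\in DS'_{m_1}$ and $\tau_2\in DS'_{m_2}$ be cuspidal, with supports $[\rho,s_1]$ and $[\rho,s_2]$. Apply Proposition \ref{key} with $\pi'=\tau_1$ and $\tau=\tau_2$. It gives an irreducible space of square integrable forms with support $[\rho,s_1+s_2]$, whose only word begins with a twist of $\tau_1$. Exchanging $\tau_1$ and $\tau_2$, we get a second such space, whose only word begins with a twist of $\tau_2$. The two spaces coincide by Proposition \ref{segment}. So $m_1=m_2$ and $s_1=s_2$, and then $\tau_1=\tau_2$.

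Denote this cuspidal representation by $\rho'$ and its support by $[\rho,s_\rho]$. The support of any cuspidal representation is a segment, so (b) holds.

Let $\pi'$ be a discrete series with support $[\rho,l]$, and let $w$ be a word of $\pi'$. By Lemma \ref{one} and the uniqueness just proved, each letter of $w$ is of the form $\nu^x\rho'$. The supports of the letters form a partition of $[\rho,l]$. Hence $l=ks_\rho$ for some $k$, and the letters are, in some order,
\begin{equation}\label{letters}
\nu_{\rho'}^{\frac{k-1}2}\rho',\ \nu_{\rho'}^{\frac{k-3}2}\rho',\ \dots,\ \nu_{\rho'}^{-\frac{k-1}2}\rho' .
\end{equation}
Conversely, Proposition \ref{key} shows by induction on $k$ that each $[\rho,ks_\rho]$ is the support of a discrete series. By Proposition \ref{segment}, $MW(\rho,l)$ is thus $D$-compatible if and only if $s_\rho\,|\,l$. By (L2), $s_\rho\,|\,d$. This proves (a).

The set of irreducible subquotients of an induced representation does not depend on the order of the factors. So, by (W3), $\pi'$ is a subquotient of the product of the representations (\ref{letters}). Any discrete series which is a subquotient of this product has support $[\rho,ks_\rho]$, and is therefore $\pi'$. The support of $\pi'$ determines $\rho$ and $k$. This proves (c).

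Finally, in (d), the two lists have the same support by (G1). So it suffices to see that a multiset $\sum_i\nu^{x_i}[\rho_i,s_{\rho_i}]$ determines the pairs $(x_i,\rho_i)$. An element $\nu^y\rho$ of largest exponent is the upper end of one of the summands. That summand must be $\nu^{x}[\rho,s_\rho]$ with $x=y-\frac{s_\rho-1}2$. We remove it and conclude by induction.\qed

\subsection{Temperedness}
We prove Corollary \ref{raman}. Write $\g(\pi')=MW(\rho,k)$. All the local components of $\rho$ are tempered (\cite{Laf2}, Th\'eor\`eme VI.10). If $k>1$, the Langlands quotient $MW(\rho,k)_v$ is tempered at no place. So the hypothesis forces $k=1$. Then $s_\rho=1$, and $\pi'=\rho'$ is cuspidal.

For $v\in V$, the representation $\rho_v$ is induced from square integrable representations. The local correspondence commutes with induction and preserves square integrability (\cite{BRe}, Section 4). So $\pi'_v=|\LJ_v|(\rho_v)$ is tempered as well.\qed

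\end{document}
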